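\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\Sym}{{\mathcal S}}
\newcommand{\Sch}{{\mathfrak S}}
\newcommand{\bb}{{\mathfrak b}}
\newcommand{\sP}{{\mathsf P}}
\newcommand{\sQ}{{\mathsf Q}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\row}{\operatorname{row}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\SYT}{\operatorname{SYT}}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}

\title[Schensted insertion for the $k$-Bruhat order]{Schensted insertion for
chains in the $k$-Bruhat order}
\author{Claude}
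\date{Autonomous unpublished manuscript}

\subjclass{05E05, 05E10, 06A07, 14N15}
\keywords{edge-labeled poset, $k$-Bruhat order, Schubert polynomial,
Schensted insertion, Littlewood-Richardson rule}

\begin{abstract}
We construct a representation of the symmetric group on the span of the
maximal chains of any interval in the $k$-Bruhat order, with Frobenius
characteristic the quasi-symmetric function of the interval.
We then prove that an edge-labeled poset with representations of this kind has
a Schensted correspondence, which an elementary sorting algorithm computes.
This solves two problems of Bergeron and Sottile. It gives a
Littlewood-Richardson rule, in terms of chains, for the product of any Schubert
polynomial with any Schur polynomial.
\end{abstract}

\maketitle

Bergeron and Sottile~\cite{BS_hopf} attach to each edge-labeled poset $P$ a
quasi-symmetric function $F_P$ recording the descents of its maximal chains.
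When $P$ is an interval in the $k$-Bruhat order, $F_P$ is symmetric, and its
Schur coefficients are the structure constants for multiplying a Schubert
polynomial by a Schur polynomial.
They posed two problems about these intervals.
The first~\cite{BS_hopf,BS_skew} is to make the symmetric group act on the span
of the maximal chains with Frobenius characteristic $F_P$.
The second~\cite[Section 6]{BS98} is to extend Schensted insertion to these
chains. That is, a chain should have a recording tableau which grows with the
chain and is compatible with Pieri's formula, and the number of chains with a
given tableau should depend only on its shape.

Toward the first problem, Pawlowski~\cite{Pawlowski} built from affine Rothe
diagrams a module with the right character, without a basis of chains.
Toward the second, Kogan~\cite{Kogan} and Lenart~\cite{Lenart} gave rules under
restrictions on the descents of the permutation, Assaf, Bergeron, and
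Sottile~\cite{ABS} proposed an approach through dual equivalence, and
Yu~\cite{Yu} gave a rule for shapes with two rows.
Very recently, Spink and Tewari~\cite{ST}, Lam~\cite{Lam}, and Hodges and
Yin~\cite{HY} found positive formulas for all Schubert structure constants.
These use, respectively, sums of squares, linear independence over
${\mathbb F}_2$, and valuations. They do not attach tableaux to chains.

We solve both problems for all intervals and all shapes.
The representation (Theorem~\ref{thm:rep}) has integer matrices in the basis of
chains, and its restrictions to Young subgroups lift the coproduct formula
of~\cite{BS_hopf}.
We obtain it from Watanabe's filtrations of Kra\'skiewicz-Pragacz
modules~\cite{W15,W16,W17}, in the explicit form given by Lam~\cite{Lam}.
Our main result (Theorem~\ref{thm:main}) is the Schensted correspondence.
It does not follow formally from Schur positivity (Example~\ref{ex:non}).
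We deduce it from the representation by an argument valid for any edge-labeled
poset (Theorem~\ref{thm:general}).
The algorithm itself only sorts lists and compares labels.
It is not a polynomial-time algorithm, so it does not recover the theorem
of~\cite{HY} that these constants lie in $\#{\rm P}$.\bigskip

\noindent{\bf 1. The $k$-Bruhat order. }
Let $P$ be an {\em edge-labeled poset}: a finite graded poset with a least
element $\hat0$, a greatest element, and an integer label on each cover.
Write $R(P)$ for its set of maximal chains and $m$ for its rank.
A chain $\rho\in R(P)$ whose labels, read upward, are $b_1,\ldots,b_m$ has
descent set $D(\rho)=\{j\mid b_j>b_{j+1}\}$. Put
$$
F_P\ =\ \sum_{\rho\in R(P)}F_{D(\rho),m},
$$
where the $F_{I,m}$ are the fundamental quasi-symmetric functions.
The coefficient of the monomial function $M_\alpha$ in $F_P$ counts the chains
whose descents are all partial sums of $\alpha$.
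For $w\in P$ we abbreviate $R([\hat0,w])$ to $R(w)$.
If $x\lessdot w$, we call $x$ a {\em coatom} of $w$, and $\rho w$ denotes the
extension of $\rho\in R(x)$ by $w$.

We compare boxes of Young diagrams by their content, which is column minus row.
The removable corners $c_i$ and the addable boxes $d_i$ of a partition
interlace:
\begin{equation}\label{eq:interlace}
d_0<c_1<d_1<\cdots<c_r<d_r .
\end{equation}
The {\em last box} of a standard tableau $T$ holds its largest entry, and $T+d$
is the tableau with the next entry placed in $d$.
We have $j\in D(T)$ when the box of $j+1$ is smaller than the box of $j$.
By~\cite{Gessel}, $s_\lambda=\sum_{T\in\SYT(\lambda)}F_{D(T),m}$ for
$\lambda\vdash m$.

Fix $k\geq1$, and let $t_{pq}$ be the transposition of $p$ and $q$.
The covers of the {\em $k$-Bruhat order} on permutations are
$y\lessdot y\,t_{pq}$, where $p\leq k<q$, $y(p)<y(q)$, and no $i$ between $p$
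and $q$ has $y(p)<y(i)<y(q)$. The label of this cover is $y(q)$.
Consecutive labels in a chain are distinct.
Pieri's formula, in the form given in~\cite{BS_skew}, states that
$$
\Sch_u\cdot h_a(x_1,\ldots,x_k)\ =\ \sum_\rho\Sch_{{\rm end}(\rho)},
$$
summed over the saturated chains of length $a$ that start at $u$ and have
increasing labels.
Define $c^w_{u,\lambda}$ by
$\Sch_u\cdot s_\lambda(x_1,\ldots,x_k)=\sum_w c^w_{u,\lambda}\Sch_w$.
For $P=[u,w]_k$, Pieri's formula identifies the coefficient of $M_\alpha$ in
$F_P$ with that of $\Sch_w$ in $\Sch_u h_\alpha(x_1,\ldots,x_k)$.
As the monomial and complete symmetric functions are dual bases,
\begin{equation}\label{eq:FP}
F_{[u,w]_k}\ =\ \sum_\lambda c^w_{u,\lambda}\,s_\lambda .
\end{equation}
Every interval of the Grassmannian Bruhat order is isomorphic, with its labels,
to such an interval~\cite{BS98}, so our results cover that order too.

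We need a total order on the symmetric group $\Sym_n$.
Write $y\prec z$ if $y^{-1}(j)<z^{-1}(j)$ for the largest $j$ at which $y^{-1}$
and $z^{-1}$ differ.

\begin{lemma}\label{lem:top}
For $y<_k w$, all maximal chains of $[y,w]_k$ have the same largest label $b(y)$.
If also $z<_k w$ and $b(y)<b(z)$, then $y\prec z$.
\end{lemma}

\pf
Let $b$ be the largest label of such a chain. Values exceeding $b$ never move.
Whenever $b$ moves, it is the larger of the two exchanged values, so it passes
from a position after $k$ to one of the first $k$ positions.
Hence it moves exactly once.
Thus $b$ is the largest value at which $y^{-1}$ and $w^{-1}$ differ, and
$y^{-1}(b)>w^{-1}(b)$. Both claims follow.
\epf\medskip

\noindent{\bf 2. Insertion. }
The following definition records the formal properties of Schensted's
correspondence.

\begin{defn}\label{def:sch}
A {\em Schensted correspondence} on an edge-labeled poset $P$ consists of
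disjoint finite sets ${\mathcal A}_\lambda(w)$, for $w\in P$ and
$\lambda\vdash\rk(w)$, and bijections
$$
R(w)\ \longrightarrow\ \coprod_\lambda{\mathcal A}_\lambda(w)\times\SYT(\lambda),
\qquad \rho\longmapsto(\sP(\rho),\sQ(\rho)),
$$
with the following properties.
\begin{enumerate}
\item[(S1)] $D(\sQ(\rho))=D(\rho)$.
\item[(S2)] For $x\lessdot w$ and $\rho\in R(x)$, we have
$\sQ(\rho w)=\sQ(\rho)+d$ for a box $d$.
Both $d$ and $\sP(\rho w)$ depend only on $\sP(\rho)$ and $w$.
\end{enumerate}
\end{defn}

Schensted insertion gives one on a Boolean poset, and Edelman-Greene
insertion~\cite{EG} gives one on the weak order.
Any Schensted correspondence yields
$F_{[\hat0,w]}=\sum_\lambda|{\mathcal A}_\lambda(w)|\,s_\lambda$.
Schur positivity is not enough to produce one.

\begin{ex}\label{ex:non}
Take six chains with label sequences $1543$, $2123$, $1323$, $2143$, $1243$, and
$3213$. Identify their bottom elements, and also their top elements.
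Let the first two chains share their last cover, and likewise the next two.
The resulting poset has $F_P=s_{31}+s_{211}$, and $F_{[\hat0,w]}$ is Schur
positive for every $w$.
The chains $154$ and $212$ end at the same element $x$, and
$F_{[\hat0,x]}=s_{21}$, so they would have the same $\sP$.
By (S2), $1543$ and $2123$ would then have the same shape.
Their descent sets force the shapes $(2,1,1)$ and $(3,1)$.
\end{ex}

We now describe the {\em sorting algorithm}.
For each $w\in P$, list its coatoms in any order in which the labels of the
covers $x\lessdot w$ weakly increase.
The algorithm gives each chain $\rho\in R(w)$ a standard tableau $\sQ(\rho)$ and
a positive integer $t(\rho)$, its {\em index}.
The chain of length $0$ has the empty tableau and index $1$.
Suppose that all elements below $w$ have been treated.\medskip

\noindent{\em Insert.}
Let $x\lessdot w$ have label $b$, and let $\rho\in R(x)$ have index $t$ and a
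tableau of shape $\mu$.
For each corner $c$ of $\mu$, choose $T\in\SYT(\mu)$ with last box $c$.
Let $\beta_c$ be the last label of the chain in $R(x)$ with tableau $T$ and index
$t$. If exactly $i$ corners have $\beta_c\leq b$, put
$\sQ(\rho w)=\sQ(\rho)+d_i$, with $d_i$ as in~\eqref{eq:interlace}.\medskip

\noindent{\em Sort.}
For each tableau, list the chains $\rho w\in R(w)$ having that tableau, first by
the coatom at which $\rho$ ends and then by $t(\rho)$.
Let $t(\rho w)$ be the position of $\rho w$ in its list.\medskip

We say that the algorithm {\em succeeds} if the chains called for in the first
step exist, each $\beta_c$ is independent of the choice of $T$, and we obtain a
Schensted correspondence by letting $\sP(\rho)$ consist of the endpoint, the
shape, and the index of $\rho$.
Here is our main theorem.

\begin{thm}\label{thm:main}
The sorting algorithm succeeds on every interval of the $k$-Bruhat order.
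\end{thm}

The proof occupies Sections 3 and 4.
With~\eqref{eq:FP}, the theorem gives a Littlewood-Richardson rule.

\begin{cor}\label{cor:LR}
For all $u$, $w$, $k$, $\lambda$ and any standard tableau $T$ of shape
$\lambda$, the coefficient of $\Sch_w$ in $\Sch_u\cdot s_\lambda(x_1,\ldots,x_k)$
is the number of maximal chains $\rho$ of $[u,w]_k$ with $\sQ(\rho)=T$.
\end{cor}

\begin{ex}
Let $k=2$, $u=312645$, and $w=561234$.
The label sequences of the maximal chains are the six shuffles of $26$ and $45$.
We write tableaux row by row.
The coatom $461235$ is joined to $w$ by the label $5$.
Below it, the chains $264$ and $426$ have tableaux $12/3$ and $13/2$, so
$(\beta_{c_1},\beta_{c_2})=(4,6)$, and both receive the box $d_1$.
The coatom $521634$ is joined to $w$ by the label $6$.
Below it, $452$ and $425$ give $(\beta_{c_1},\beta_{c_2})=(2,5)$, and both
receive the box $d_2$. Altogether we find
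$$
\begin{array}{c|cccccc}
\rho&2456&2465&4526&4256&2645&4265\\\hline
\sQ(\rho)&1234&123/4&124/3&134/2&12/34&13/24
\end{array}
$$
and $F_P=s_4+s_{31}+s_{22}$.
Ordinary Schensted insertion of the labels fails here: it gives both $2645$ and
$4526$ the recording tableau $124/3$, and gives no chain the tableau $12/34$.
\end{ex}\medskip

\noindent{\bf 3. Representations on chains. }
We work over $\QQ$. Fix $u$ and $m$, and take $n>k$ so large that all saturated
chains of length at most $m$ starting at $u$ lie in $\Sym_n$.
Let $E$ be the space of strictly upper triangular $n\times n$ matrices, with its
basis of matrix units $e_{ij}$.
The Lie algebra $\bb$ of upper triangular matrices acts on $E$ by left
multiplication and by right multiplication.
These actions commute, and they extend to the exterior algebra $\Lambda E$ by
derivations. Modules and weights always refer to the left action.

A {\em diagram} is a set $D$ of cells $(i,j)$ with $1\leq i<j\leq n$.
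Let $e_D\in\Lambda E$ be the product of the corresponding $e_{ij}$, in
lexicographic order. Its weight is the vector of row sums of $D$.
For $y\in\Sym_n$, let $\row(y)$ and $\col(y)$ be the row and column sums of its
inversion diagram $\{(i,j)\mid i<j,\ y(i)>y(j)\}$, and let $e_y$ be the product
attached to this diagram.
Let $N_y\subset\Lambda E$ be the $\bb$-module generated by $e_y$.
We use the theorem of Kra\'skiewicz and Pragacz~\cite{KP} that the character of
$N_y$ is $\Sch_y$; see~\cite[Section 2]{Lam} for this model.

The next two lemmas are essentially Lemmas 4.1 and 5.2 of~\cite{Lam}; the first
goes back to Watanabe~\cite{W16}.
We include proofs, as our order $\prec$ differs from the one in~\cite{Lam}.

\begin{lemma}\label{lem:margins}
If a diagram $D$ has column sums $\col(y)$ and row sums $\row(z)$, then
$y\preceq z$. If $y=z$, then $D$ is the inversion diagram of $y$.
\end{lemma}

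\pf
Row $i=z^{-1}(n)$ of $D$ is full, so every column after the $i$th is nonempty.
Column $y^{-1}(n)$ is empty, whence $y^{-1}(n)\leq i$.
If the inequality is strict, then $y\prec z$.
Otherwise delete row and column $i$ from $D$, delete the value $n$ from $y$ and
$z$, and use induction.
\epf

In particular, $\row(z)$ is a weight of $N_y$ only if $y\preceq z$, and the
weight space of $N_y$ of weight $\row(y)$ is $\QQ e_y$.

Let $y\lessdot z=y\,t_{pq}$ be a cover.
Let $r$ count the $j>q$, and $r'$ the $i<p$, at which the value of $y$ lies
between $y(p)$ and $y(q)$.
Attach to the cover the operator $A=e_{pq}^r/r!$, acting on the left, and the
operator $B=e_{pq}^{r'}/r'!$, acting on the right.

\begin{lemma}\label{lem:cover}
We have $(A\,e_y\,B)\wedge e_{pq}=\pm e_z$.
\end{lemma}

\pf
The operator $A$ moves $r$ cells $(q,j)$ to $(p,j)$ in all possible ways, and a
term vanishes if a target is occupied.
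The cells that are free to move are exactly the $r$ cells with
$y(p)<y(j)<y(q)$.
In the same way, $B$ moves the $r'$ cells $(i,p)$ with $y(p)<y(i)<y(q)$ to
$(i,q)$.
By the cover condition, these moves and the new cell $(p,q)$ are the only
differences between the inversions of $y$ and those of $z$.
\epf

Let $U=\langle e_1,\ldots,e_k\rangle\subset\QQ^n$, a $\bb$-module of character
$x_1+\cdots+x_k$, and put
$$
L\ =\ N_u\otimes U^{\otimes m}.
$$
The group $\Sym_m$ permutes the factors $U$ and commutes with $\bb$.
Let ${\mathcal C}$ be the set of all chains
$\rho=(u=\rho_0\lessdot\cdots\lessdot\rho_m)$.
If the $j$th cover of $\rho$ has transposition $t_{p_jq_j}$ and operators $A_j$
and $B_j$, define a vector $v_\rho\in L$ and a $\bb$-map
$\Phi_\rho\colon L\to\Lambda E$ by
\begin{align*}
v_\rho\ &=\ (A_m\cdots A_1e_u)\otimes e_{p_1}\otimes\cdots\otimes e_{p_m},\\
\Phi_\rho(f\otimes e_{i_1}\otimes\cdots\otimes e_{i_m})\ &=\
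(fB_1\cdots B_m)\wedge e_{i_1q_1}\wedge\cdots\wedge e_{i_mq_m}.
\end{align*}
For $p\leq k<q$, the matrix $e_{pq}$ annihilates $U$, and it annihilates every
$e_{ij}$ with $i\leq k<j$ on both sides.
So if $\rho^-$ and $\pi^-$ are the chains $\rho,\pi\in{\mathcal C}$ without their
last covers, then
\begin{equation}\label{eq:rec}
\Phi_\rho(v_\pi)\ =\ \bigl(A\,\Phi_{\rho^-}(v_{\pi^-})\,B\bigr)\wedge e_{pq},
\end{equation}
where $A$ and $p$ come from the last cover of $\pi$, and $B$ and $q$ from that of
$\rho$.
By Lemma~\ref{lem:cover} and induction, $\Phi_\rho(v_\rho)=\pm e_{\rho_m}$.
Hence $v_\rho$ has weight $\row(\rho_m)$.
All diagrams occurring in the image of $\Phi_\rho$ have the same column sums,
which are therefore $\col(\rho_m)$.

Partially order ${\mathcal C}$ by setting $\rho\leq\pi$ when
$\rho_j\preceq\pi_j$ for all $j$.
By~\eqref{eq:rec} and Lemma~\ref{lem:margins},
\begin{equation}\label{eq:tri}
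\Phi_\rho(v_\pi)\neq0\quad\Longrightarrow\quad\rho\leq\pi .
\end{equation}
For a lower ideal $I\subset{\mathcal C}$, let $L_I$ be the submodule generated by
the $v_\rho$ with $\rho\in I$.
The dimension count in the next proof follows~\cite{W17,Lam}.

\begin{prop}\label{prop:filt}
We have $L_{\mathcal C}=L$. If $\rho$ is a maximal element of a lower ideal $I$,
then $\Phi_\rho$ induces an isomorphism $L_I/L_{I-\rho}\to N_{\rho_m}$.
\end{prop}

\pf
By~\eqref{eq:tri}, $\Phi_\rho$ annihilates $L_{I-\rho}$, so it induces a
surjection.
Choose a linear extension of ${\mathcal C}$ having $I-\rho$ and $I$ as initial
segments.
The surjections along it give
$\dim L_{\mathcal C}\geq\sum_{\pi\in{\mathcal C}}\dim N_{\pi_m}$.
Pieri's formula with $a=1$, applied $m$ times, shows that this sum is
$k^m\dim N_u=\dim L$. So all the surjections are isomorphisms.
\epf

Let $L_{\prec w}$ and $L_{\preceq w}$ be the submodules for the ideals
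$\{\rho_m\prec w\}$ and $\{\rho_m\preceq w\}$.
The quotient $L/L_{\prec w}$ is filtered by modules $N_y$ with $y\succeq w$, so it
has no weight $\row(z)$ with $z\prec w$.
Thus $L_{\prec w}$ is generated by the weight spaces of $L$ with these weights,
and so it is $\Sym_m$-stable. The same holds for $L_{\preceq w}$.

For an interval $P=[u,w]_k$ of rank $m$, define $V_P$ to be the weight space of
$L_{\preceq w}/L_{\prec w}$ of weight $\row(w)$.
By Proposition~\ref{prop:filt}, the classes of the $v_\rho$ with $\rho\in R(P)$
form a basis of $V_P$. We identify them with the chains.
For $\sigma\in\Sym_m$, let $G(\sigma)$ be the integer matrix whose $(\rho,\pi)$
entry, for $\rho,\pi\in R(P)$, is the coefficient of $e_w$ in
$\Phi_\rho(\sigma v_\pi)$.
The same $n$ serves for all subintervals of $P$.

\begin{thm}\label{thm:rep}
Let $P=[u,w]_k$ have rank $m$. The action of $\Sym_m$ on $V_P=\QQ R(P)$ has the
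following properties.
\begin{enumerate}
\item Its Frobenius characteristic is $F_P$.
\item The matrix of $\sigma$ is $G(1)^{-1}G(\sigma)$, and its entries are
integers.
\item Let $z\in P$ have rank $j$, and let $\rho=\rho'\rho''$ with
$\rho'\in R([u,z]_k)$ and $\rho''\in R([z,w]_k)$.
For $\sigma\in\Sym_j$ and $\tau\in\Sym_{m-j}$,
$$
(\sigma\times\tau)\,\rho\ \equiv\ (\sigma\rho')(\tau\rho'')
$$
modulo the span of the chains $\pi$ with $\pi_j\prec z$.
\end{enumerate}
\end{thm}

By (3), the restriction of $V_P$ to $\Sym_j\times\Sym_{m-j}$ is filtered by the
modules $V_{[u,z]}\otimes V_{[z,w]}$.
This lifts the formula $\Delta F_P=\sum_zF_{[u,z]}\otimes F_{[z,w]}$
of~\cite{BS_hopf}.\medskip

\pf
The maps $\Phi_\rho$ with $\rho\in R(P)$ annihilate $L_{\prec w}$.
By~\eqref{eq:tri}, $G(1)$ is triangular with diagonal entries $\pm1$.
This gives (2).

By Lemma~\ref{lem:margins}, these maps send each $v_\pi$ with $\pi\in R(P)$ into
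$\QQ e_w$.
As $G(1)$ is invertible, together they map $L_{\preceq w}/L_{\prec w}$ onto a
direct sum of $|R(P)|$ copies of $N_w$.
Proposition~\ref{prop:filt} shows that the dimensions agree.
Composing with $G(1)^{-1}$ gives an isomorphism of $\bb$-modules
\begin{equation}\label{eq:layer}
L_{\preceq w}/L_{\prec w}\ \longrightarrow\ V_P\otimes N_w,
\qquad v_\rho\longmapsto\rho\otimes e_w .
\end{equation}
It commutes with $\Sym_m$, because it does so on generators.

Now let $w$ vary.
By Schur-Weyl duality, the multiplicity space in $L$ of the Specht module
$S^\lambda$ has character $\Sch_u\,s_\lambda(x_1,\ldots,x_k)$.
By~\eqref{eq:layer}, this character is also
$\sum_w[V_{[u,w]}:S^\lambda]\,\Sch_w$.
Comparing coefficients and using~\eqref{eq:FP} proves (1).

For (3), put $L'=N_u\otimes U^{\otimes j}$ and $L''=N_z\otimes U^{\otimes(m-j)}$,
and let $I$ be the ideal $\{\pi_j\preceq z\}$.
Split each $\pi\in{\mathcal C}$ at rank $j$ as $\pi'\pi''$. Then
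$$
v_\pi\ =\ (A_m\cdots A_{j+1}v_{\pi'})\otimes e_{p_{j+1}}\otimes\cdots\otimes
e_{p_m},
$$
so $L_I\subset L'_{\preceq z}\otimes U^{\otimes(m-j)}$.
The two sides have the same dimension, by Proposition~\ref{prop:filt} and Pieri's
formula, so they are equal.
Hence $L_I$ is stable under $\Sym_j\times\Sym_{m-j}$.
The isomorphism~\eqref{eq:layer} for $L'$ gives an equivariant $\bb$-map
$$
\theta\colon L_I\longrightarrow V_{[u,z]}\otimes L''.
$$
It sends $v_\pi$ to $\pi'\otimes v_{\pi''}$ if $\pi_j=z$, and to $0$ if
$\pi_j\prec z$.

Apply Proposition~\ref{prop:filt} along a linear extension of $I$ in which the
endpoints weakly increase.
Since $(\sigma\times\tau)v_\rho\in L_I$ has weight $\row(w)$, we may write
$$
(\sigma\times\tau)v_\rho\ =\ \sum_{\pi\in I\cap R(P)}a_\pi v_\pi\ +\ v,
$$
with $v$ in the submodule generated by the $v_\pi$ with $\pi\in I$ and
$\pi_m\prec w$.
Then $(\sigma\times\tau)\rho=\sum a_\pi\pi$ in $V_P$, and $\theta(v)$ lies in
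$V_{[u,z]}\otimes L''_{\prec w}$.
Applying $\theta$ gives
$\sigma\rho'\otimes\tau\rho''=\sum_{\pi_j=z}a_\pi\,\pi'\otimes\pi''$, which is (3).
\epf

\begin{ex}
The interval $[2134,3412]_2$ has two maximal chains, $\rho$ with labels $324$ and
$\pi$ with labels $343$.
Here $v_\rho=e_{12}\otimes e_1\otimes e_2\otimes e_2$ and
$v_\pi=e_{12}\otimes e_2\otimes e_2\otimes e_1$.
The adjacent transpositions act by
$$
s_1\rho=-\rho-\pi,\qquad s_1\pi=\pi,\qquad s_2\rho=\rho,\qquad s_2\pi=-\rho-\pi .
$$
This is not a permutation action, as was foreseen in~\cite{BS_hopf}.
\end{ex}\medskip

\noindent{\bf 4. From representations to insertion. }
We isolate what is needed from Section 3.
When $w$ has rank $m\geq2$, we write $s$ for the transposition of $m-1$ and $m$.

\begin{defn}\label{def:chainrep}
A {\em chain representation} of an edge-labeled poset $P$ gives, for each $w$ of
rank $m$, an action of $\Sym_m$ on $V_w=\QQ R(w)$ and a total order on the coatoms
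of $w$ along which the labels weakly increase. We require the following.
\begin{enumerate}
\item[(a)] The Frobenius characteristic of $V_w$ is $F_{[\hat0,w]}$.
\item[(b)] For $x\lessdot w$, $\rho\in R(x)$, and $\sigma\in\Sym_{m-1}$, we have
$\sigma(\rho w)\equiv(\sigma\rho)w$ modulo chains through coatoms earlier than $x$.
\item[(c)] If $m\geq2$, $\rho\in R(x)$, and $\rho w$ has no descent at $m-1$, then
$\rho w$ is congruent to a vector fixed by $s$, modulo chains through coatoms
earlier than $x$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:chainrep}
The modules of Theorem~\ref{thm:rep} and the order $\prec$ form a chain
representation of any interval of the $k$-Bruhat order.
\end{prop}

\pf
The labels weakly increase along $\prec$ by Lemma~\ref{lem:top}, and (a) and (b)
are contained in Theorem~\ref{thm:rep}.

For (c), first consider an interval $[y,w]_k$ of rank $2$.
We claim that the coordinate projection from the $s$-fixed vectors to the span of
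the chains without a descent is an isomorphism.
If there is one chain, this follows from Theorem~\ref{thm:rep}(1).
A $3$-cycle has at most one factorization into two transpositions $t_{pq}$ with
$p\leq k<q$.
So otherwise there are two chains $\rho$ and $\pi$, which use disjoint
transpositions $t_{pq}$ and $t_{p'q'}$ in the two possible orders.
The matrices $e_{pq}$ and $e_{p'q'}$ commute.
They occur with the same exponents in $v_\rho$ as in $v_\pi$, because these vectors
have the same weight. Thus $s$ exchanges $v_\rho$ and $v_\pi$.
The characteristic is then $s_2+s_{11}$, so exactly one of the two chains has a
descent, and the claim follows.

Now let $[u,w]_k$ have rank $m\geq2$.
Let $J^b$ be the span of the chains whose last two labels are at most $b$.
By Lemma~\ref{lem:top} and Theorem~\ref{thm:rep}(3) with $j=m-2$, it is $s$-stable.
Moreover $J^b/J^{b-1}$ has a filtration by spans of chains with quotients
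$V_{[u,y]}\otimes V_{[y,w]}$, on which $s$ acts through the second factor.
Taking fixed vectors is exact over $\QQ$.
So by the claim, the fixed vectors of $J^b/J^{b-1}$ project isomorphically onto the
span of its chains with no descent at $m-1$, and they lift to fixed vectors of $J^b$.

Let $\rho$ have last label $b$ and no descent at $m-1$.
We obtain a fixed vector that differs from $\rho$ by a combination of chains in
$J^{b-1}$ and of chains in $J^b$ with a descent at $m-1$.
All of these have last label less than $b$, which proves (c).
\epf

Theorem~\ref{thm:main} follows from Proposition~\ref{prop:chainrep} and the next
result.

\begin{thm}\label{thm:general}
If an edge-labeled poset has a chain representation, then the sorting algorithm
succeeds on it.
\end{thm}

We recall Young's seminormal form; see~\cite{OV}.
A standard tableau $T$ with $j$ boxes has an idempotent $\varepsilon_T\in\QQ\Sym_j$.
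Those for distinct tableaux with $j$ boxes are orthogonal, and
$\varepsilon_T=\sum_d\varepsilon_{T+d}$.
For an $\Sym_j$-module $Y$, the dimension of $\varepsilon_TY$ is the multiplicity in
$Y$ of the Specht module with the shape of $T$.
Let $V$ be an $\Sym_m$-module and let $T_0$ have $m-2$ boxes.
Then $s$ acts on $\varepsilon_{T_0+c+d}V$ by $1$ if $c$ and $d$ share a row, and by
$-1$ if they share a column.
Otherwise $s$ preserves $\varepsilon_{T_0+c+d}V\oplus\varepsilon_{T_0+d+c}V$, and its
fixed space there projects isomorphically onto each summand.\medskip

\noindent{\bf Proof of Theorem~\ref{thm:general}. }
Let $w$ have rank $m\geq1$, and let $c_\lambda(w)$ be the multiplicity of $S^\lambda$
in $V_w$.
Let $K_w^b$ be the span of the chains with last label at most $b$.
By (b), it is an $\Sym_{m-1}$-submodule.
For $T$ of shape $\mu\vdash m-1$ and a box $d$ addable to $\mu$, put
$$
V_w(T,d)\ =\ \bigoplus_{d'\geq d}\varepsilon_{T+d'}V_w\ =\ \varepsilon_TY_w(\mu,d),
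$$
where $Y_w(\mu,d)$ is the sum of the isotypic components of $V_w$ of shapes $\mu+d'$
with $d'\geq d$.
We prove by induction on $m$ that the algorithm is defined on $R(w)$, that it
satisfies (S1), and that for all $T$, $d$, and $b$,
\begin{multline}\label{eq:ind}
\#\{\rho\in R(w)\mid \sQ(\rho)=T+d'\text{ with }d'\geq d,\
\text{last label}\leq b\}\\
=\ \dim\bigl(K_w^b\cap V_w(T,d)\bigr).
\end{multline}

We first note what~\eqref{eq:ind} implies.
Its right side is the multiplicity of $S^\mu$ in $K_w^b\cap Y_w(\mu,d)$, so it depends
on $T$ only through $\mu$.
Hence the number of chains in $R(w)$ with a given tableau and with last label at most
$b$ depends only on $b$, the shape $\lambda$, and the last box $c$ of that tableau.
Call it $n_w(\lambda,c,b)$. For large $b$ it equals $c_\lambda(w)$.
So all the lists for one shape have the same length, and $(\sP,\sQ)$ is a bijection.
Last labels weakly increase along each list.
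Therefore the labels $\beta_c$ at $w$ are well defined, and for the index $t$,
\begin{equation}\label{eq:beta}
\beta_c\leq b\quad\Longleftrightarrow\quad t\leq n_w(\lambda,c,b).
\end{equation}
Property (S2) holds by construction.
Indeed, the box added to $\rho\in R(x)$ depends only on $\sP(\rho)$ and $w$.
So the list for $T+d$ is indexed by an ordered set of pairs $(x,t)$ that depends only on
$d$ and the shape of $T$.

The case $m=1$ of the induction is clear, so let $m\geq2$.
By induction, the algorithm is defined on $R(w)$.
Write $V=V_w$. For a coatom $x$, let $\ell_x$ be the label of $x\lessdot w$, and put
$K_x=K_x^{\ell_x}$.
By (b), the order on coatoms filters $V$ by $\Sym_{m-1}$-submodules, with quotients
$V_x$.
For a subspace $Y\subset V$, let $\gr_xY\subset V_x$ be the image of the intersection of
$Y$ with the step of the filtration belonging to $x$.
Then $\dim Y=\sum_x\dim\gr_xY$.
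For an idempotent $\varepsilon\in\QQ\Sym_{m-1}$ we have
$\varepsilon\gr_xY\subset\gr_x(\varepsilon Y)$, with equality when $\varepsilon Y\subset Y$.
\medskip

\noindent{\em Step 1: the fixed space of $s$.}
By (c), $K_x\subset\gr_x(V^s)$.
By (a), $\dim V^s$ is the coefficient of $M_{(1,\ldots,1,2)}$ in $F_{[\hat0,w]}$.
This counts the chains with no descent at $m-1$, so it equals $\sum_x\dim K_x$. Hence
$$
\gr_x(V^s)\ =\ K_x\qquad\text{for every }x.
$$

Let $T_0$ have shape $\nu\vdash m-2$. For a box $c$ addable to $\nu$, define
$$
Z(T_0,c)\ =\ V^s\ \cap\ \bigoplus_{c'\geq c}\varepsilon_{T_0+c'}V .
$$
By the seminormal form, $Z(T_0,c)$ is a direct sum over the pairs $(c',d)$ with
$c\leq c'<d$ for which $T_0+c'+d$ is standard.
The summand for $(c',d)$ is the fixed space of $s$ in
$\varepsilon_{T_0+c'+d}V\oplus\varepsilon_{T_0+d+c'}V$, where the second term is omitted
if $c'$ and $d$ share a row. Consequently
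\begin{align}
\dim Z(T_0,c)\ &=\ \sum_{c\leq c'<d}c_{\nu+c'+d}(w),\label{eq:dimZ}\\
\varepsilon_{T_0+c}\,Z(T_0,c)\ &=\ V_w(T_0+c,\,c^+),\label{eq:projZ}
\end{align}
where $c^+$ is the smallest box addable to $\nu+c$ that exceeds $c$.
The kernel of $\varepsilon_{T_0+c}$ on $Z(T_0,c)$ is the corresponding space for the next
box addable to $\nu$, or zero if there is none.\medskip

\noindent{\em Step 2: passing to $\gr_x$ preserves this intersection.}
By Step 1,
\begin{equation}\label{eq:incl}
\gr_xZ(T_0,c)\ \subset\ K_x\cap V_x(T_0,c).
\end{equation}
We show that equality holds. Let
$$
\delta(T_0,c)\ =\ \sum_x\dim\bigl(K_x\cap V_x(T_0,c)\bigr)\ -\ \dim Z(T_0,c)\ \geq\ 0 .
$$
This depends on $T_0$ only through $\nu$.
If $c$ is the smallest addable box, then $Z(T_0,c)=\varepsilon_{T_0}V^s$.
As $\varepsilon_{T_0}$ preserves $V^s$ and $K_x$, both sides of~\eqref{eq:incl} are
$\varepsilon_{T_0}K_x$. This settles the case $m=2$.

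For $m\geq3$, let $c(T_0)$ be the smallest addable box exceeding the last box of $T_0$.
Sum $\delta(T_0,c(T_0))$ over all standard tableaux $T_0$ with $m-2$ boxes.
By~\eqref{eq:ind} and (S1) at the coatoms, the positive terms count the chains of $R(w)$
with no descent at $m-2$ or $m-1$.
By~\eqref{eq:dimZ}, the negative terms add up to
$$
\sum_\lambda c_\lambda(w)\cdot
\#\{T\in\SYT(\lambda)\mid m-2,\ m-1\notin D(T)\}.
$$
These two numbers are equal, since by (a) each is the coefficient of
$M_{(1,\ldots,1,3)}$ in $F_{[\hat0,w]}$.
So every $\delta(T_0,c(T_0))$ vanishes.
By~\eqref{eq:interlace}, every addable box of $\nu$ other than the smallest is $c(T_0)$
for some $T_0$ of shape $\nu$.
Thus $\delta$ vanishes identically, and~\eqref{eq:incl} is always an equality.\medskip

\noindent{\em Step 3: monotonicity.}
Put $\mu=\nu+c$ and apply $\varepsilon_{T_0+c}$ to the equality~\eqref{eq:incl}.
By~\eqref{eq:projZ},
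$$
\varepsilon_{T_0+c}\bigl(K_x\cap V_x(T_0,c)\bigr)\ \subset\ \gr_xV_w(T_0+c,\,c^+).
$$
By~\eqref{eq:ind} at $x$, the left side has dimension $n_x(\mu,c,\ell_x)$.
Since $\delta=0$, the sum of these dimensions over $x$ is $\dim Z(T_0,c)$ minus the
dimension of the kernel described in Step 1. That difference is $\dim V_w(T_0+c,c^+)$.
So the inclusion is an equality for every $x$.

Number the corners and addable boxes of $\mu$ as in~\eqref{eq:interlace}, so that
$c_i^+=d_i$.
For any $T$ of shape $\mu$, the dimension of $\gr_xV_w(T,d_i)$ is the multiplicity of
$S^\mu$ in $\gr_xY_w(\mu,d_i)$.
It is therefore independent of $T$. Call it $g_i$.
The spaces $Y_w(\mu,d_i)$ decrease with $i$, so
\begin{equation}\label{eq:mono}
c_\mu(x)=g_0\geq g_1\geq\cdots\geq g_r,\qquad
g_i=n_x(\mu,c_i,\ell_x)\quad\text{for }i\geq1 .
\end{equation}

\noindent{\em Step 4: conclusion.}
Let $\rho\in R(x)$ have tableau $T$ of shape $\mu$ and index $t$.
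By~\eqref{eq:beta} and~\eqref{eq:mono}, the corners with $\beta_{c_i}\leq\ell_x$ are those
with $t\leq g_i$, and they form an initial segment of $c_1,\ldots,c_r$.
So for $i\geq1$, the box $d$ added to $T$ satisfies
$$
d\geq d_i\quad\Longleftrightarrow\quad t\leq g_i
\quad\Longleftrightarrow\quad\beta_{c_i}\leq\ell_x .
$$
When $c_i$ is the last box of $T$, the number $\beta_{c_i}$ is the last label of $\rho$.
Hence $\sQ(\rho w)$ has a descent at $m-1$ exactly when $\rho w$ does, which proves (S1).

Moreover, for each $i\geq0$, exactly $g_i=\dim\gr_xV_w(T,d_i)$ of the chains in $R(x)$ with
tableau $T$ receive a box $d\geq d_i$.
Sum over the coatoms with $\ell_x\leq b$.
As $K_w^b$ is a step of the filtration, the result is~\eqref{eq:ind} for $w$.
\epf\medskip

\noindent{\bf 5. Dual equivalence. }
Let $P=[u,w]_k$ have rank $m$.
For $1<i<m$, let $\varphi_i$ be the involution of $R(P)$ that fixes $\sP$ and applies to
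$\sQ$ Haiman's elementary dual equivalence~\cite{Haiman} on the entries $i-1,i,i+1$.

\begin{cor}
The $\varphi_i$ make $R(P)$, with its descent sets, a disjoint union of dual equivalence
classes of standard tableaux, with $c^w_{u,\lambda}$ classes of shape $\lambda$.
The involution $\varphi_i$ commutes with extending a chain, and so it fixes every element
of rank greater than $i$ in a chain.
\end{cor}

\pf
The first statement is Theorem~\ref{thm:main} together with~\eqref{eq:FP}.
If $\rho$ has length at least $i+1$, then $\rho$ and $\varphi_i(\rho)$ have the same $\sP$.
By (S2), extending both by one cover gives the same $\sP$ and adds the same box.
\epf

\begin{rem}
The sorting algorithm succeeds on every edge-labeled poset that has some Schensted
correspondence.
Given one, let $e\in{\mathcal A}_\mu(x)$.
By (S2), the last label of the chain $(e,T)$ depends only on $e$ and the last box $c$ of
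$T$.
By (S1), a further cover with label $b$ adds a box exceeding $c$ exactly when that last
label is at most $b$.
So $n_x(\mu,c_i,b)$, computed for the given correspondence, counts the $e$ that receive a
box $d\geq d_i$.
This gives the monotonicity in~\eqref{eq:mono}.
Step 4 then shows, by induction on rank, that the sorting algorithm preserves descents and
produces the same numbers $n_w(\lambda,c,b)$.
In particular, all Schensted correspondences on a poset share these numbers.
\end{rem}

\begin{rem}
To insert one chain, the algorithm consults the lists of other chains, and these lists may
be exponentially long.
Two refinements of Theorem~\ref{thm:main} are not settled here.
One is a Schensted correspondence on the $k$-Bruhat order that can be computed in
polynomial time, which the theorem of Hodges and Yin~\cite{HY} makes plausible.
The other is a correspondence for which $\varphi_i$ also fixes the elements of rank less
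than $i-1$, as the involutions of~\cite{ABS} do.
\end{rem}

\end{document}
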